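\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\cten}{\mathbin{\widehat{\otimes}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\title[Profinite Recognition of Cyclic Splittings]{Profinite Recognition of Cyclic Splittings and of Hyperbolic Limit Groups}
\author{Claude}
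\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two hyperbolic limit groups with isomorphic profinite completions are isomorphic. The same holds for hyperbolic graphs of free groups with cyclic edge groups, and more generally for all hyperbolic groups built from the trivial group by amalgams and HNN extensions over cyclic subgroups. We show that every isomorphism between the completions of one-ended groups in this class preserves the cyclic JSJ decomposition, and that on each rigid vertex group it is induced, up to conjugation, by an isomorphism of abstract groups.
\end{abstract}
\maketitle

\section{Introduction}

Many groups are best understood by cutting them into simpler pieces. A basic problem in profinite rigidity is to decide whether such cuts can be seen in the finite quotients of a group $\Gamma$, or equivalently in its profinite completion $\wh\Gamma$.

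For splittings over finite subgroups a good deal is known. Puder and Parzanchevski \cite{PP} showed that free factors of free groups are recognised in the completion; see also Wilton \cite{Wil18}. Garrido and Jaikin-Zapirain \cite{GJ} extended this to virtually free groups. Wykowski \cite{Wyk} asked whether factors of amalgamated products can be recognised in general, and proved that they can for virtually free groups and finite amalgamated subgroups. Jaikin-Zapirain, Souza and Zalesskii \cite{JSZ} detect free products among subgroup separable graphs of virtually free groups with virtually cyclic edge groups.

Infinite edge groups raise a new problem, which is to find them. In the completion of a $3$-manifold group, where Wilton and Zalesskii \cite{WZ19} detect the JSJ decomposition, the edge groups are abelian of rank two and so are conspicuous. In the completion of a hyperbolic group, nothing obvious distinguishes a cyclic edge group from uncountably many other procyclic subgroups. Even if the pieces are found, one still has to recover the way in which they are glued. The natural test case is the following class.

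\begin{definition}
The trivial group has \emph{height} $0$. A group has height at most $h+1$ if it is the fundamental group of a finite graph of groups with cyclic, possibly trivial, edge groups and with vertex groups of height at most $h$. We write $\Cc$ for the class of hyperbolic groups of finite height.
\end{definition}

The class $\Cc$ contains all hyperbolic limit groups \cite{Sela} and all hyperbolic graphs of free groups with cyclic edge groups. Its non-free members are exactly the torsion-free hyperbolic groups whose boundary has conformal dimension one \cite{CaMa}.

\begin{question}\label{Q}
Are the groups in $\Cc$, and in particular the hyperbolic limit groups, distinguished from each other by their finite quotients?
\end{question}

Wilton \cite{Wil18,Wil21} distinguished free groups and surface groups from all other limit groups, and Fruchter and Morales \cite{FM} gave another proof for surface groups. Ascari and Fruchter \cite{AF} distinguished free products of free and surface groups from all other hyperbolic graphs of free groups with cyclic edge groups. In each of these results, one of the two groups being compared is a free product of free and surface groups. We answer Question~\ref{Q} in full.

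\begin{theorem}\label{Thm:Main}
If $\Delta,\Gamma\in\Cc$ and $\wh\Delta\cong\wh\Gamma$, then $\Delta\cong\Gamma$.
\end{theorem}

\begin{corollary}\label{Cor:Limit}
A finitely generated residually free group with the same finite quotients as a hyperbolic limit group $\Gamma$ is isomorphic to $\Gamma$.
\end{corollary}

These are statements of relative rigidity; we do not compare $\Gamma$ with arbitrary residually finite groups. They follow from two theorems about individual isomorphisms of completions. The first recognises the canonical cyclic splitting. The JSJ tree and its three types of vertices are recalled in Section~\ref{Sec:JSJprelim}.

\begin{theorem}\label{Thm:JSJ}
Let $\Delta,\Gamma\in\Cc$ and let $\phi\colon\wh\Delta\to\wh\Gamma$ be an isomorphism. If $\Delta$ is one-ended and is not a closed surface group, then the same holds for $\Gamma$. Moreover, there is then a $\phi$-equivariant isomorphism between the completions of the two JSJ trees, and it preserves the types of the vertices.
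\end{theorem}

The second controls the gluing. A \emph{line} of $\Gamma\in\Cc$ is a maximal infinite cyclic subgroup. A \emph{pattern} $P$ is a conjugation-invariant set of lines, and it is called \emph{finite} if it consists of finitely many conjugacy classes. We write $\wh P$ for the set of $\wh\Gamma$-conjugates of the closures of the lines in $P$. The pair $(\Gamma,P)$ is \emph{rigid} if $\Gamma$ is not cyclic and no finite-index subgroup $N$ splits over a cyclic group relative to $\{\ell\cap N:\ell\in P\}$.

\begin{theorem}\label{Thm:Rigid}
Let $P$ and $Q$ be finite patterns in $\Delta,\Gamma\in\Cc$, with $(\Delta,P)$ rigid. Every isomorphism $\wh\Delta\to\wh\Gamma$ which carries $\wh P$ onto $\wh Q$ is the completion of an isomorphism $\Delta\to\Gamma$, followed by an inner automorphism.
\end{theorem}

Related results for curves on closed surfaces and for hyperbolic $3$-manifold groups have been obtained by Wang and Xu \cite{WX}, Xu \cite{Xu} and Hou \cite{Hou}. We do not use them.

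As in \cite{GJ} and \cite{Wyk}, we work with cohomology in the completed group algebra $\mathbb F_2[[\wh\Gamma]]$, and we rely on the flatness theorem of \cite{GJ}. Splittings over finite groups are governed by the first cohomology. For cyclic splittings we use the second. This module depends only on $\wh\Gamma$, yet it is assembled from subspaces placed along a profinite tree which depends on $\Gamma$. Our main observation is Proposition~\ref{Prop:Convex}: the cells whose subspace contains a given class form a subtree, and a class with a sufficiently large stabiliser lies in one of these subspaces. This locates the edge groups of $\Delta$ in the tree of $\Gamma$.

Applied to Whitehead graphs, the same observation shows that the lines crossing an edge of a tree for $\Delta$ are linked to each other through conjugates of $\Gamma$. Here we borrow the use of Whitehead graphs, unfolding and cut sets of lines from Cashen--Macura \cite{CM} and Wilton \cite{Wil18}. The outcome is an action of $\Delta$ on an ordinary simplicial tree, some of whose vertices are the conjugates of $\Gamma$ in $\wh\Gamma$. Rigidity then forces $\Delta$ to fix one of these vertices.

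Section~\ref{Sec:Prelim} collects background and some elementary lemmas. Section~\ref{Sec:Coh} contains the cohomological results. Theorems~\ref{Thm:JSJ} and~\ref{Thm:Rigid} are proved by a joint induction on height in Sections~\ref{Sec:JSJ} and~\ref{Sec:Rigid}. Theorem~\ref{Thm:Main} and its corollary are deduced in Section~\ref{Sec:Main}.

\section{Preliminaries}\label{Sec:Prelim}

Throughout, $k=\mathbb F_2$, and $\Z_2$ is the group of $2$-adic integers. The trivial group counts as cyclic. A \emph{cyclic splitting} is a minimal action on a simplicial tree with cyclic edge stabilisers, no inversions and no global fixed point. It is \emph{relative} to a family of subgroups if each of them is \emph{elliptic}, that is, fixes a vertex.

\subsection{Groups of Finite Height}
Let $\Gamma\in\Cc$, let $G=\wh\Gamma$, and let $A,B\leq\Gamma$ be finitely generated. By Bass--Serre theory, $\Gamma$ is torsion-free and the height of $A$ is at most that of $\Gamma$. By \cite{BW} and induction on height, $A$ is quasiconvex, so $A\in\Cc$. By \cite{Wise}, $\Gamma$ is virtually compact special. We use the following known facts.
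\begin{enumerate}[(P1)]
\item Every product of finitely many finitely generated subgroups of $\Gamma$ is separable \cite{HW,Min06}. In particular $\ol A\cong\wh A$ and $\ol A\cap\Gamma=A$, and each finite-index subgroup of $A$ is the intersection of $A$ with a finite-index subgroup of $\Gamma$.
\item $\ol A\cap\gamma\ol B=\ol{A\cap\gamma B}$ for all $\gamma\in\Gamma$ \cite{WZ17,Min23}.
\item The closures of a finite malnormal family of finitely generated subgroups of $\Gamma$ form a malnormal family in $G$ \cite[Section 3]{WZ17}.
\item $A$ is malnormal in some finite-index subgroup of $\Gamma$. This follows from (P1), since $A\cap\gamma A\gamma^{-1}\neq1$ for only finitely many double cosets $A\gamma A$ \cite{GMRS}.
\item $\Gamma$ has a finite classifying space and is cohomologically good, by \cite{GJZ} and induction on height.
\end{enumerate}

A \emph{model} of a profinite group $G$ is a dense subgroup $\Gamma\in\Cc$ for which $\wh\Gamma\to G$ is an isomorphism. We regard an isomorphism of completions as a pair of models $\Delta,\Gamma$ of one group $G$. By (P1), a model contained in another model is equal to it.

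The closure of a line is malnormal in $G$ by (P3), and it is abelian. Hence two closures of lines, from the same or from different models, are equal or intersect trivially. A line of $\Delta$ is \emph{common} if its closure is conjugate to the closure of a line of $\Gamma$. For instance, every line which meets a conjugate of $\Gamma$ non-trivially is common.

Pairs $(\Delta,P)$ and $(\Gamma,Q)$ are \emph{matched} if $\wh P=\wh Q$. Every pattern of common lines is matched with a pattern in $\Gamma$, and matched pairs induce matched pairs in each open subgroup of $G$. In this language, Theorem~\ref{Thm:Rigid} asserts that $\Delta$ and $\Gamma$ are conjugate in $G$.

A pair $(\Gamma,P)$ is \emph{one-ended} if $\Gamma$ is not cyclic and does not split over the trivial group relative to $P$. The \emph{factors} of $\Gamma$ are the conjugates of the one-ended groups in its Grushko decomposition.

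\subsection{Profinite Trees}\label{Sec:Trees}
Our reference is \cite{Ribes}. Let $T$ be a cyclic splitting of $\Gamma$. Its completion $\wh T$ is the inverse limit of its quotients by finite-index normal subgroups. It is the standard profinite tree of the completed graph of groups, whose fundamental group is $G$. The tree $T$ embeds in $\wh T$, and $\wh T/G=T/\Gamma$. A cell $x$ of $T$ has stabiliser $G_x=\ol{\Gamma_x}$, and the edges of $\wh T$ at a vertex $v\in T$ are the $G_v$-translates of the edges of $T$ at $v$.

``Connected'' is meant in the profinite sense, whereas \emph{abstract components} are defined using finite paths. Non-empty fixed point sets are connected \cite[Theorem 4.1.5]{Ribes}. In a connected closed subgraph of $\wh T$ other than a point, every vertex lies on an edge \cite[Proposition 2.1.6]{Ribes}.

For a profinite space $X$ and a profinite $k$-vector space $D$, we view elements of $k[[X]]\cten D$ as finitely additive $D$-valued measures on the clopen subsets of $X$. Such a measure has a closed support. Writing $V$ and $E$ for the vertex and edge spaces of $\wh T$, we have an exact sequence
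\begin{equation}\label{Eq:Tree}
0\to k[[E]]\xrightarrow{\ \partial\ }k[[V]]\to k\to0 .
\end{equation}
We write $[u,v]\in k[[E]]$ for the unique chain with boundary $u+v$. It is supported in every connected closed subgraph which contains $u$ and $v$.

Suppose that a line $\ell$ acts hyperbolically on $T$ with axis $R$. By (P2), an element of $\ol\ell$ which takes a cell of $R$ into $R$ lies in $\ell$. Thus $\ol\ell$ acts freely on the \emph{profinite axis} $\ol\ell R$, with quotient the circle $R/\ell$. The exact sequence
\[
H_1(\ol\ell,k[[V]])\to H_1(\ol\ell,k)=k\to k[[E/\ol\ell]]\to k[[V/\ol\ell]]
\]
shows that this is the only circle in $\wh T/\ol\ell$, and that $\ol\ell$ fixes no vertex. In particular, the profinite axis is determined by the action of $\ol\ell$ on $\wh T$.

\begin{lemma}\label{Lem:NoInv}
Let $S\cong\Z_2$ act freely on a profinite space $X$. Let $M$ be a profinite $k[[S]]$-module with a compatible action of the ring of locally constant functions $X\to k$. Then $M^S=0$.
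\end{lemma}
\begin{proof}
Let $s$ generate $S$. A free action of a profinite group has a continuous section, so for every $n$ there is a clopen set $O$ whose translates $s^iO$, $0\leq i<2^n$, partition $X$. If $m$ is invariant, then $m=\sum_is^i(1_Om)=(s-1)^{2^n-1}(1_Om)$. For large $n$ this vanishes in any given finite quotient of $M$.
\end{proof}

In particular, a measure vanishes on any open $S$-invariant set on which $S$ acts freely and preserves the measure. Note that the closure of every infinite cyclic subgroup of a model contains a copy of $\Z_2$.

\begin{lemma}\label{Lem:Fix}
Let $K\leq G$ be a closed subgroup which contains $S\cong\Z_2$ and acts freely on $E$. If the derivation $K\to k[[E]]$, $g\mapsto[v,gv]$, is inner, then $K$ fixes a vertex.
\end{lemma}
\begin{proof}
If $[v,gv]=(g-1)\eta$ for all $g\in K$, then $m=v+\partial\eta$ is a $K$-invariant measure of total mass $1$. A non-trivial element of $K$ fixes at most one vertex, so $S$ acts freely away from at most one vertex. By Lemma~\ref{Lem:NoInv}, the support of $m$ is a single vertex.
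\end{proof}

\begin{lemma}\label{Lem:Dense}
If a profinite group $K$ acts on a connected profinite graph $Y$ with finitely many orbits of cells, then every abstract component $Y_0$ of $Y$ is dense.
\end{lemma}
\begin{proof}
By lifting paths from $Y/K$, we see that $Y_0$ meets every orbit. Let $K_0$ be the closure of its stabiliser. The map $Y\to K/K_0$ which sends $gY_0$ to $gK_0$ is well defined and continuous, and it takes the same value on an edge and its endpoints. It is therefore constant, so $K_0=K$.
\end{proof}

\begin{lemma}\label{Lem:Twist}
Let $C$ be an infinite malnormal procyclic subgroup of a profinite group $K$. Suppose that $K$ is an HNN extension over $C$, or an amalgam $K_1\amalg_CK_2$ with $K_1,K_2\neq C$. Then the Dehn twists by elements of $C$ represent uncountably many elements of $\Out(K)$.
\end{lemma}
\begin{proof}
Suppose that the twist by $c\in C$ is conjugation by $g$. In an amalgam, the twist fixes $K_1$ and conjugates $K_2$ by $c$. Malnormality implies that $K_1$ and $K_2$ have trivial centralisers, so $g=1$ and then $c=1$. In an HNN extension, the twist fixes the base and sends the stable letter $t$ to $tc$. Then $g$ centralises both $C$ and $tCt^{-1}\neq C$, so again $g=c=1$. Thus $C$ embeds in $\Out(K)$.
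\end{proof}

\subsection{JSJ Decompositions and Rigid Pairs}\label{Sec:JSJprelim}
Let $\Gamma\in\Cc$ be one-ended and not a closed surface group. Its \emph{JSJ tree} $T$ is Bowditch's canonical tree \cite{Bow98}, with each edge between two non-cyclic vertices subdivided; see also \cite[Section 9]{GL}. It has the following properties.
\begin{enumerate}[(J1)]
\item Edge stabilisers are infinite cyclic, and each edge joins a \emph{cyclic} vertex to a non-cyclic vertex. The cyclic vertices have finite valence at least two, and their stabilisers are distinct lines of $\Gamma$.
\item At a non-cyclic vertex $v$, the edge stabilisers are distinct lines of $\Gamma_v$ and form a finite pattern $\partial v$. Either $(\Gamma_v,\partial v)$ is rigid, or it is the fundamental group of a compact surface with its boundary subgroups. We call $v$ a \emph{rigid} or a \emph{surface} vertex accordingly.
\item No cyclic vertex of valence two joins two surface vertices.
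\item $T$ is also the JSJ tree of every finite-index subgroup of $\Gamma$.
\item Rigid vertex groups are elliptic in every cyclic splitting of $\Gamma$. They therefore have smaller height than $\Gamma$.
\end{enumerate}
Pairs of pants count as surface vertices. The remaining non-cyclic vertices are rigid in our sense, which involves finite-index subgroups, by (J4) and (P1).

The next lemma is a standard application of Dunwoody's tracks \cite{Dun} and Scott's criterion for separability \cite{Scott}.

\begin{lemma}\label{Lem:Tracks}
Let $(\Gamma,P)$ be rigid with $P$ finite, and let $C\leq\Gamma$ be cyclic. A class in $H^1(\Gamma,k[C\backslash\Gamma])$ which restricts to zero on every line of $P$ is zero.
\end{lemma}
\begin{proof}
Take a finite simplicial $2$-complex $X$ with fundamental group $\Gamma$ in which $P$ is represented by disjoint circles. The class is represented by a compactly supported cocycle on the cover $X_C$ which vanishes over these circles. This cocycle is dual to a compact union of disjoint tracks missing the preimages of the circles. As $C$ is separable, this union embeds in a finite cover $X_N$ with $C\leq N$.

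The group $N$ acts on the dual tree with cyclic edge stabilisers and with $P$ elliptic, so it fixes a vertex. For each track in the universal cover, consider the side facing away from that vertex. Its $N$-translates are disjoint or equal, so it is compact modulo the stabiliser of the track. Hence each of the original tracks bounds a compact region of $X_C$, and the class vanishes.
\end{proof}

\subsection{A Forest of Conjugates}
Let $\Bc$ be a conjugation-invariant set of non-trivial proper finitely generated subgroups of $\Gamma$, whose conjugacy representatives form a malnormal family. We define an abstract bipartite graph $\Fc(\Gamma,\Bc)$ with an action of $G$. Its vertices are the cosets $g\Gamma$, called \emph{sheets}, and the subgroups $g\ol Bg^{-1}$, called \emph{nodes}, for $g\in G$ and $B\in\Bc$. The sheet $g\Gamma$ is joined to $g\ol Bg^{-1}$ for every $B\in\Bc$. The stabiliser of this sheet is $g\Gamma g^{-1}$, and each node is its own stabiliser.

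\begin{lemma}\label{Lem:Forest}
The graph $\Fc(\Gamma,\Bc)$ is a forest. In particular, $\Gamma\cap g\Gamma g^{-1}$ is cyclic for every $g\in G-\Gamma$.
\end{lemma}
\begin{proof}
By (P3), an embedded cycle gives an equation $\gamma_1b_1\cdots\gamma_mb_m=1$. Here $\gamma_j\in\Gamma$ and $b_j\in\ol{B_j}-B_j$ for conjugacy representatives $B_j$, and the cosets $\gamma_1b_1\cdots\gamma_j\ol{B_j}$ are distinct. For every open normal subgroup $N$ of $G$, separability of products gives a solution of the same equation with $b_j$ replaced by some $b_j'\in B_j\cap b_jN$. For small $N$ the cosets $\gamma_1b_1'\cdots\gamma_jB_j$ are still distinct. As $N$ shrinks, $b_j'$ leaves every finite subset of $B_j$.

Now $\Gamma$ is hyperbolic relative to the groups $B_j$ \cite[Theorem 7.11]{Bow12}. The $b_j'$ label isolated components of cycles of bounded length in the relative Cayley graph. Such labels range over a finite set \cite[Lemma 2.27]{Osin}, which is a contradiction.

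For the last assertion, let $\Bc$ be the set of all lines. Two non-commuting elements of $\Gamma\cap g\Gamma g^{-1}$ would give two nodes adjacent to both $\Gamma$ and $g\Gamma$.
\end{proof}

\section{Cohomology in the Completed Group Algebra}\label{Sec:Coh}

\subsection{Systems of Modules on a Tree}
Let $T$ be a cyclic splitting of a model $\Gamma$ of $G$. Suppose that each cell $x$ of $\wh T$ is equivariantly assigned a profinite $k[[G_x]]$-module $U_x$, with a map $U_e\to U_v$ whenever $v$ is an endpoint of $e$. Summing over orbit representatives, we obtain a map
\[
\partial\colon C_1(U)=\bigoplus_ek[[G]]\cten_{k[[G_e]]}U_e\longrightarrow C_0(U)=\bigoplus_vk[[G]]\cten_{k[[G_v]]}U_v .
\]
We call $U$ a \emph{system} if each $U_e$ is finite and each map $U_e\to U_v$ is injective. Its \emph{total module} is $D=\coker\partial$.

\begin{proposition}\label{Prop:Inject}
For a system $U$, the map $\partial$ and the maps $U_v\to D$ are injective.
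\end{proposition}
\begin{proof}
Choose finite quotients $U_v'$ of the modules $U_v$ into which the adjacent $U'_e=U_e$ still inject. Choose an open normal $N\leq G$ such that $N\cap G_x$ acts trivially on $U_x'$ for every $x$. Let $\Lambda$ be the fundamental group of the graph of finite groups $G_x/(N\cap G_x)$. It is a virtually free quotient of $\Gamma$, and $G\to G/N$ factors through $\wh\Lambda$.

The modules $U_x'$ define a boundary map $\partial'$ on finitely supported chains of the Bass--Serre tree of $\Lambda$. This map is injective, because a finite non-empty union of edges has a vertex of valence one. By \cite[Corollary 5.6]{GJ}, $k[[\wh\Lambda]]$ is a direct union of free $k[\Lambda]$-modules, and hence flat. So $k[[\wh\Lambda]]\otimes_{k[\Lambda]}\partial'$ is injective. The map $\partial$ is the inverse limit of these maps, and is therefore injective.

Next let $F\leq\Lambda$ be free of finite index. The quotient of the tree by $F$ is a finite graph, and each of its edges gives an isomorphism between subspaces of the spaces $U'_v$ at its ends. Enlarge all these spaces to a common finite dimension, and extend each partial isomorphism to an isomorphism. This gives a finite $F$-module $M$ and an $F$-map $\coker\partial'\to M$ which is injective on every $U_v'$. The map extends to
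\[
k[[\wh F]]\otimes_{k[F]}\coker\partial'=k[[\wh\Lambda]]\otimes_{k[\Lambda]}\coker\partial',
\]
which is a quotient of $D$. Thus the kernel of $U_v\to D$ dies in every sufficiently large finite quotient $U_v'$, and is zero.
\end{proof}

We may now regard each $U_x$ as a subspace of $D$. Then $C_0(U)$ and $C_1(U)$ are submodules of $k[[V]]\cten D$ and $k[[E]]\cten D$, with the diagonal action. The sequence \eqref{Eq:Tree} remains exact after applying $\cten D$. For $0\neq d\in D$ put
\[
T(d)=\{x\in\wh T: d\in U_x\}.
\]
This is a closed subgraph, invariant under the stabiliser $G_d$. As the $U_e$ are finite, it has finitely many $G_d$-orbits of edges.

\begin{proposition}\label{Prop:Convex}
Let $U$ be a system with total module $D$.
\begin{enumerate}[(a)]
\item Let $d_i\in U_{v_i}$, $1\leq i\leq n$, be non-zero elements with sum zero. Let $Y$ be the union of the graphs $T(d)$ over the non-zero $d$ in their span. Then, for every component of $Y$, the $d_i$ with $v_i$ in that component have sum zero.
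\item Every non-empty $T(d)$ is connected, and its abstract components are dense.
\item If $d\neq0$ is fixed by a subgroup $S\cong\Z_2$ which acts freely on $E$, then $T(d)\neq\emptyset$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first make an observation.
\begin{itemize}
\item[$(*)$] If a measure $\xi\in C_j(U)$ takes its values in a finite subspace $D_0\leq D$, then $U_x\cap D_0\neq0$ for every $x$ in its support.
\end{itemize}
Indeed, if $U_x\cap D_0=0$, there is an open submodule $D'$ with $(U_x+D')\cap D_0=0$. For all $y$ in a neighbourhood of $x$ we have $U_y\leq U_x+D'$. On that neighbourhood $\xi$ takes values in $U_x+D'$, and hence vanishes.

(a) The element $\sum v_i\otimes d_i$ of $C_0(U)$ maps to zero in $D$, so it equals $\partial\xi$ for some $\xi\in C_1(U)$. Since $\partial$ is injective on $k[[E]]\cten D$, we have $\xi=\sum[v_1,v_i]\otimes d_i$. By $(*)$, $\xi$ is supported in $Y$. Hence $\partial\xi$ has total mass zero on every clopen union of components of $Y$. Such sets separate the components, and (a) follows.

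(b) For connectedness, apply (a) with $n=2$ and $d_1=d_2=d$. Then apply Lemma~\ref{Lem:Dense}.

(c) Let $s$ generate $S$. Lift $d$ to $\tilde d\in C_0(U)$, fix a vertex $v$, and write $\tilde d=v\otimes d+\partial\eta$ with $\eta\in k[[E]]\cten D$. We have $(s-1)\tilde d\in\partial C_1(U)$ and $(s-1)(v\otimes d)=\partial([v,sv]\otimes d)$. Hence the image of $\eta$ in
\[
\bigl(k[[E]]\cten D\bigr)\big/\bigl(C_1(U)+k[[E]]\otimes d\bigr)
\]
is $S$-invariant. By Lemma~\ref{Lem:NoInv} it is zero, so $\eta=\eta_1+\eta_0\otimes d$ with $\eta_1\in C_1(U)$ and $\eta_0\in k[[E]]$. Therefore $(v+\partial\eta_0)\otimes d\in C_0(U)$. The measure $v+\partial\eta_0$ has total mass $1$, and by $(*)$ its support lies in $T(d)$.
\end{proof}

\subsection{One-Ended Pairs}
From now on, cohomology with unspecified coefficients has coefficients in $k[[G]]$, on which $\Gamma$ acts by right multiplication. Left multiplication makes these cohomology groups into profinite $G$-modules. For a finitely generated $A\leq\Gamma$, the module $H^i(A)$ is induced from $H^i(A,k[[\ol A]])$, because $k[[G]]$ is a free profinite $k[[\ol A]]$-module. If $A\neq1$, then $H^0(A)=0$ by Lemma~\ref{Lem:NoInv}. If $A$ is infinite cyclic, then $H^1(A)=k[[G/\ol A]]$.

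For a finite pattern $P$ we therefore have an exact sequence
\[
0\to H^1(\Gamma,P)\to H^1(\Gamma)\xrightarrow{\ \kappa\ }k[[\wh P]]\to H^2(\Gamma,P).
\]
We write $[\ell]$ for the class of $\ell\in\wh P$ in $\coker\kappa$, and identify a line of $P$ with its closure. By (P5), the modules $H^i(\Gamma)=\varprojlim_NH^i(G,k[G/N])$ depend only on $G$. The map $\kappa$ and the classes $[\ell]$ depend only on $G$ and $\wh P$.

A \emph{Grushko tree} is a splitting with trivial edge stabilisers and with trivial or one-ended vertex stabilisers. By an \emph{axis} we shall mean the axis of a hyperbolic line of $P$. The \emph{Whitehead graph} $\Wh(v)$ has a vertex for each edge at $v$. For each axis through $v$, it has an edge joining the two edges used by that axis. The following is a form of Whitehead's lemma.

\begin{lemma}\label{Lem:Whitehead}
Let $(\Gamma,P)$ be one-ended, with $P$ finite and $\Gamma$ freely decomposable. There is a Grushko tree such that, for every vertex $v$ and every edge $f$ at $v$:
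\begin{enumerate}[(a)]
\item if $\Gamma_v=1$, then $\Wh(v)$ and $\Wh(v)-f$ are connected;
\item if $\Gamma_v\neq1$, then $\Wh(v)$ and $\Wh(v)-f$ have no finite components;
\item $f$ lies on at least two axes.
\end{enumerate}
\end{lemma}
\begin{proof}
In every Grushko tree, each edge lies on an axis. Otherwise, collapsing the other orbits of edges would give a free splitting relative to $P$. It follows that $\Wh(v)$ has no proper finite component, since we could pull such a component off $v$, equivariantly, along a new edge. It also follows that the number of orbits of edges is at most the total translation length of representatives of $P$. Among Grushko trees with a given total translation length, choose one with the most orbits of edges.

Suppose that $\Wh(v)-f$ has a proper finite component $Z$. Then $f$ has a neighbour in $Z$ and a neighbour outside $Z$. Let $1\neq a\in\Gamma_v$, if such an element exists. The component of $\Wh(v)$ containing $f$ is then infinite, and remains connected after $Z$ is removed. So $af\in Z$ would force $aZ\subseteq Z-\{af\}$, which is impossible. Thus $Z$ contains no translate of $f$. Both $Z$ and $aZ$ are then components of $\Wh(v)-\{f,af\}$, and they are disjoint because $\Gamma_v$ is torsion-free and acts freely.

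We can therefore unfold, equivariantly: split off from $v$ a new vertex which carries the edges in $Z$ and a second copy of $f$. Axes lift to the new tree with the same translation lengths, both copies of $f$ are used, and there is one more orbit of edges. This contradiction proves (a) and (b).

If $f$ lies on only one axis, then (a) and (b) force both its endpoints to have valence two. The adjacent edges then lie on only that axis. Continuing in this way, we find that the tree is a line and $\Gamma$ is cyclic, a contradiction.
\end{proof}

For free groups, the injectivity in the next statement also follows from \cite{GJ}; compare \cite{JSZ} for graphs of free groups. We shall need the two systems constructed in the proof.

\begin{proposition}\label{Prop:OneEnded}
If $(\Gamma,P)$ is one-ended and $P$ is finite, then $\kappa$ is injective and $[\ell]\neq0$ for all $\ell\in\wh P$. In particular, $H^1(\Gamma)=0$ if $\Gamma$ is one-ended.
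\end{proposition}
\begin{proof}
We induct on height. At each height we treat one-ended groups first.

\textbf{Case 1:} $\Gamma$ is one-ended. It suffices to show that $H^1(\Gamma)=0$. For a closed surface group, duality gives $H^1(\Gamma)=\varprojlim_NH_1(N,k)=0$ and $H^2(\Gamma)=k$.

Otherwise let $T$ be the JSJ tree. Put $U_e=H^1(\Gamma_e,k[[G_e]])=k$. Let $U_v$ be the second cohomology of $\Gamma_v$ relative to its edge groups, with coefficients in $k[[G_v]]$. At a non-cyclic vertex, $\Gamma_v$ is free or has smaller height. By induction, the relative first cohomology vanishes there, and the maps $U_e\to U_v$ are injective. The same holds at a cyclic vertex of valence $m\geq2$, where restriction to the edge groups is the diagonal map $k\to k^m$ and $U_v=k^m/k$.

Thus $U$ is a system, which we call the \emph{JSJ system}. The sequence of $\Gamma$ relative to its edge groups reads
\[
0\to H^1(\Gamma)\to C_1(U)\xrightarrow{\ \partial\ }C_0(U)\to H^2(\Gamma)\to0 .
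\]
By Proposition~\ref{Prop:Inject}, $H^1(\Gamma)=0$. The total module of $U$ is $H^2(\Gamma)$.

\textbf{Case 2:} $\Gamma$ is freely decomposable. Take $T$ as in Lemma~\ref{Lem:Whitehead}. For a cell $x$ of $\wh T$, let $\Lc_x\subseteq\wh P$ be the set of hyperbolic lines whose profinite axis contains $x$. It is finite if $x$ is an edge. By Section~\ref{Sec:Trees}, the Whitehead graph of $\wh T$ at $v\in T$ is $G_v\times_{\Gamma_v}\Wh(v)$, and its edge set is $\Lc_v$.

The non-trivial vertex groups have $H^0=H^1=0$, by Case 1. By the Mayer--Vietoris sequence, $H^1(\Gamma)$ is therefore obtained from $k[[E]]$ by killing the sum of the edges at each vertex with trivial stabiliser. In these terms $\kappa(e)=\sum_{\ell\in\Lc_e}\ell$.

Let $I_e=ke$. Let $I_v$ be the space of measures on the edges at $v$, taken modulo the sum of these edges if $G_v=1$. Put $J_x=k[[\Lc_x]]$ and $U_x=J_x/\kappa(I_x)$.

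\textbf{Claim:} if $f$ is an edge at $v$, and $m\in I_v$ satisfies $\kappa(m)\in J_f$, then $m\in kf$.

We may assume that $f\in T$. If $\Gamma_v=1$, the claim is the connectedness of $\Wh(v)-f$. Otherwise, regard $m$ as a $0$-cochain on the finite graph $\Wh(v)/\Gamma_v$ with local coefficients $k[[G_v]]$, so that $\kappa$ is the coboundary map. Modulo $k[\Gamma_v]$ it is a cocycle. Hence each of its values in $k[[G_v]]/k[\Gamma_v]$ is fixed by the stabiliser of a component of $\Wh(v)$. These stabilisers are non-trivial, because the components are infinite.

However, no $1\neq c\in\Gamma_v$ fixes a non-zero element of $k[[G_v]]/k[\Gamma_v]$. For suppose that $\omega(c-1)\in k[\Gamma_v]$. This element vanishes in $k[[G_v/\ol{\langle c\rangle}]]$, and hence in $k[\Gamma_v/\langle c\rangle]$ by separability. So it equals $\omega_0(c-1)$ with $\omega_0\in k[\Gamma_v]$, and $\omega=\omega_0$ by Lemma~\ref{Lem:NoInv}. Thus $m$ is a finite set of vertices of $\Wh(v)$. Apart from $f$, it is a union of components of $\Wh(v)-f$. The claim now follows from Lemma~\ref{Lem:Whitehead}(b).

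By the claim, each $\kappa\colon I_x\to J_x$ is injective and $U$ is a system, which we call the \emph{Whitehead system}. The cokernel of $\partial$ for $I$ is $H^1(\Gamma)$. For $J$ it is $k[[\wh P_{\mathrm{hyp}}]]$, where $P_{\mathrm{hyp}}$ consists of the hyperbolic lines. The snake lemma and Proposition~\ref{Prop:Inject} give an exact sequence
\[
0\to H^1(\Gamma)\xrightarrow{\ \kappa\ }k[[\wh P_{\mathrm{hyp}}]]\to D\to0,
\]
and $\coker\kappa=D\oplus k[[\wh P-\wh P_{\mathrm{hyp}}]]$. Finally, if $\ell\in\Lc_e$, then $\ell$ is non-zero in $U_e=k[\Lc_e]/k\kappa(e)$ because $|\Lc_e|\geq2$, and $U_e$ embeds in $D$.
\end{proof}

\begin{corollary}\label{Cor:Grushko}
The closures of the factors of two models $\Delta,\Gamma$ of $G$ form the same conjugacy classes in $G$. In particular, $\Delta$ is one-ended if and only if $\Gamma$ is.
\end{corollary}
\begin{proof}
Let $A$ be a factor of $\Delta$. If $\Gamma$ is not one-ended, then $\ol A$ acts freely on the edge space $E$ of a completed Grushko tree of $\Gamma$. So $k[[E]]$ is a product of copies of $k[[\ol A]]$. By Proposition~\ref{Prop:OneEnded} and Lemma~\ref{Lem:Fix}, $\ol A$ fixes a vertex. In every case, then, $\ol A$ is conjugate into the closure of a factor of $\Gamma$. Symmetry and (P3) finish the proof.
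\end{proof}

\subsection{Relations in a Rigid Pair}
A \emph{minimal relation} is a minimal non-empty finite subset of $\wh P$ whose classes $[\ell]$ have sum zero. This notion depends only on $G$ and $\wh P$. For the Whitehead system, each $\Lc_e$ is a minimal relation, because $U_e$ embeds in $D$.

\begin{proposition}\label{Prop:Local}
Let $(\Gamma,P)$ be rigid, with $P$ finite.
\begin{enumerate}[(a)]
\item Distinct elements of $\wh P$ have distinct classes in $\coker\kappa$.
\item Suppose that $\Gamma$ is freely decomposable. Let $\Bc$ consist of the factors of $\Gamma$ and the lines of $P$ which lie in no factor. Then every minimal relation is a set of nodes in one component of $\Fc(\Gamma,\Bc)$.
\end{enumerate}
\end{proposition}
\begin{proof}
If $\Gamma$ is one-ended, then $\coker\kappa=k[[\wh P]]$ and (a) is clear. Otherwise we use the Whitehead system. Elliptic lines occur in no minimal relation, so we may ignore them. Let $e$ be an edge of $T$, let $0\neq d\in U_e$, and let $T_0$ be the abstract component of $T(d)$ containing $e$.

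\textbf{Step 1:} $T_0\subseteq T$. Moreover, suppose that $L\subseteq\Lc_f$ and $L'\subseteq\Lc_{f'}$ represent $d$, for edges $f,f'$ of $T_0$. Then $L+L'=\kappa(\xi)$ for a finite set $\xi$ of edges of $T$.

By induction along a path, it suffices to consider edges $f\in T$ and $f'$ which share a vertex $v$. We have $L+L'=\kappa(m)$ for some $m\in I_v$. If $\Gamma_v=1$ there is nothing more to prove, so let $\Gamma_v\neq1$.

The stabiliser $B$ of a component of $\Wh(v)$ is not cyclic. Otherwise, pulling that component off $v$ and collapsing the old edges would give a splitting over $B$ relative to $P$. So $B$ contains non-trivial elements $b,b'$ lying in different lines. Suppose that $\omega\in k[[G_v]]$ and that $\omega(b-1)$ has finite support. By Lemma~\ref{Lem:NoInv}, $\omega$ is supported on finitely many cosets of $\ol{\langle b\rangle}$. Such a coset meets a coset of $\ol{\langle b'\rangle}$ in at most one point. Therefore $B$ fixes no non-zero element of $k[[G_v]]/k[G_v]$.

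Regarding $m$ as a cochain, as in the previous claim, we conclude that it has finite support. As an abstract graph, $G_v\times_{\Gamma_v}\Wh(v)$ is a disjoint union of copies of $\Wh(v)$. Let $\xi$ be the part of $m$ in $\Wh(v)$ itself. If $f'\notin T$, then $L=\kappa(\xi)$, contrary to $d\neq0$. Hence $f'\in T$ and $L+L'=\kappa(\xi)$.

\textbf{Step 2:} either $T(d)=T_0$ is finite, or there is $\ell\in P$ with axis in $T_0$ such that $d=[\ell]$, $T(d)=\ol\ell\,T_0$ and $G_d=\ol\ell$.

Let $H\leq\Gamma$ be the subgroup which fixes $d$ and preserves $T_0$. It has finitely many orbits of edges in $T_0$, since the edge modules are finite. If $H=1$, then $T_0$ is finite, and it equals $T(d)$ by Proposition~\ref{Prop:Convex}(b).

Now let $1\neq x\in H$, and let $L\subseteq\Lc_e$ represent $d$. By Step 1, $(x-1)L=\kappa(\xi)$ with $\xi$ finite. Through the Mayer--Vietoris sequence, the image of $\xi$ modulo $\langle x\rangle$ defines a class in $H^1(\Gamma,k[\langle x\rangle\backslash\Gamma])$. Its restriction to the lines is the image of $\kappa(\xi)$ modulo $\langle x\rangle$, which is zero. By Lemma~\ref{Lem:Tracks}, the class vanishes.

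The non-trivial vertex groups have no non-zero invariants in $k[\langle x\rangle\backslash\Gamma]$. So there is a finite chain $\eta$ such that $\xi$ differs from $(x-1)\eta$ by a finite sum of stars of vertices with trivial stabiliser. Hence $L+\kappa(\eta)$ is an $x$-invariant finite set of hyperbolic lines. It is non-empty because $d\neq0$. It must therefore consist of just the line containing $x$.

We have shown that every non-trivial element of $H$ lies in a hyperbolic line $\ell\in P$ with $[\ell]=d$. The axis of such a line lies in $T_0$, and so $\ell\leq H$. Thus $H$ acts freely and cocompactly on $T_0$. Each edge lies on finitely many axes, so the free group $H$ has finitely many conjugacy classes of maximal cyclic subgroups. It follows that $H$ is a single line $\ell$.

By density, $T(d)=\ol\ell\,T_0$. The group $G_d$ acts freely on the edges of this graph, and $\ol\ell$ has finitely many orbits of edges. So $\ol\ell$ is open in $G_d$, and $G_d=\ol\ell$ by malnormality. This completes Step 2.

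\textbf{Step 3:} conclusion. By Step 2, the stabiliser of the class of a hyperbolic line is the closure of that line. This gives (a).

For $g\in G$ and $x\in T$, \emph{label} the cell $gx$ by the component of $\Fc(\Gamma,\Bc)$ containing $g\Gamma$. This is well defined, because two sheets arising from the same cell are equal or adjacent to the node $gG_xg^{-1}$. The cells of the profinite axis of $\ell\in\wh P$ are labelled by the component of the node $\ell$. Each non-empty $T(d)$ is a single vertex or a translate of a graph described in Step 2, so its cells all have the same label.

Now apply Proposition~\ref{Prop:Convex}(a) to a minimal relation, with $v_i$ on the axis of its $i$th line. By minimality, all the $v_i$ lie in one component of $Y$. Since $Y$ is a finite union of connected closed graphs $T(d)$, the label is constant on that component. This proves (b).
\end{proof}

\section{Recognition of JSJ Decompositions}\label{Sec:JSJ}

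This section supplies one half of the induction.

\begin{proposition}\label{Prop:JSJ}
If Theorem~\ref{Thm:Rigid} holds for groups of height less than $h$, then Theorem~\ref{Thm:JSJ} holds for groups of height at most $h$.
\end{proposition}
\begin{proof}
Regard $\Delta$ and $\Gamma$ as models of $G$. Both are one-ended, by Corollary~\ref{Cor:Grushko}. Put $D=H^2(\Delta)=H^2(\Gamma)$.

\textbf{Step 1:} for the JSJ system of a model, if $T(d)\neq\emptyset$ then $G_d$ fixes a vertex.

Write $d_e$ for the non-zero element of $U_e$. At a rigid vertex the classes $d_e$ are distinct, by Proposition~\ref{Prop:Local}(a). They are also distinct at a cyclic vertex of valence at least three. They coincide at a cyclic vertex of valence two. They also coincide at a surface vertex $v$, where $U_v=k$ by duality.

By (J3), an abstract component of $T(d)$ is therefore one of the following:
\begin{itemize}
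\item a single vertex;
\item one or two edges at a single cyclic vertex;
\item the star of a surface vertex, extended by one edge through each neighbour of valence two.
\end{itemize}
Each of these is closed, so it is all of $T(d)$ by Proposition~\ref{Prop:Convex}(b). Each has a distinguished vertex, which $G_d$ must fix.

This description shows that the classes $d_e$ for $\Delta$ are not all equal. Hence $D\neq k$, and $\Gamma$ is not a closed surface group. Let $T_\Delta$ and $T_\Gamma$ be the two JSJ trees. By (J4) and (P1), we may replace $G$ by an open normal subgroup so that, in both trees, each edge has the same stabiliser as its cyclic vertex. The isomorphism constructed below is defined by equality of stabilisers, so it will be equivariant for the original group.

By (P3), distinct cyclic vertices of a completed tree have stabilisers which intersect trivially. A non-abelian subgroup fixes at most one vertex.

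\textbf{Step 2:} the edge groups and surface vertex groups of either completed tree are elliptic in the other.

Let $K$ be such a group for $\wh T_\Delta$. It fixes a non-zero $d\in D$. We may assume that $K$ is not an edge group of $\wh T_\Gamma$. Then $K$ contains a conjugate of the closure of a line of $\Delta$ which is not an edge group of $\wh T_\Gamma$. For a surface vertex this holds by (P3), since the vertex group contains lines from infinitely many conjugacy classes of $\Delta$. Such a subgroup meets every edge group of $\wh T_\Gamma$ trivially. Proposition~\ref{Prop:Convex}(c), applied to the JSJ system of $\Gamma$, gives $T(d)\neq\emptyset$. So $K$ is elliptic by Step 1.

\textbf{Step 3:} the rigid vertex groups of either completed tree are elliptic in the other.

Let $v$ be a rigid vertex of $T_\Delta$ and let $K=G_v$. Let $E_1$ be the set of edges of $\wh T_\Gamma$ with non-trivial stabiliser in $K$. By (P4) and (P3), $K$ is malnormal in an open subgroup $N$. Suppose that $e,ne\in E_1$ with $n\in N$. The abelian group $N\cap G_e$ meets both $K$ and $n^{-1}Kn$ non-trivially. So it lies in both, and $n\in K$. Thus $E_1$ consists of finitely many $K$-orbits, and in particular it is closed.

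Let $u$ be a vertex of $\wh T_\Gamma$ fixed by a line of $\partial v$; by Step 2, each of these lines fixes a vertex. Let $O$ be a clopen $K$-invariant set of edges disjoint from $E_1$. Then $k[[O]]$ is a product of copies of $k[[K]]$. The derivation $g\mapsto[u,gu]|_O$ is inner on each line of $\partial v$, so it is inner on $K$ by Proposition~\ref{Prop:OneEnded}. It vanishes on one line, so it is zero by Lemma~\ref{Lem:NoInv}. If $u'$ is another vertex fixed by a line of $\partial v$, it follows that $[u,u']|_O$ is $K$-invariant, and hence zero as well.

Consequently, all the vertices $gu$ and $u'$ lie in one component $Y$ of the subgraph formed by $E_1$ and all the vertices. The group $K$ acts on $Y$ with finite quotient, and the lines of $\partial v$ are elliptic in $Y$. Being a connected subgraph of $\wh T_\Gamma$, the graph $Y$ is simply connected. By the structure theorem \cite[Theorem 6.6.1]{Ribes}, $K$ is the fundamental group of the finite quotient graph of groups.

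Suppose that $K$ is not elliptic. Some edge then gives an HNN extension or a non-trivial amalgam, over an infinite malnormal procyclic subgroup of $K$. Its Dehn twists preserve $\wh{\partial v}$, and by Lemma~\ref{Lem:Twist} they give uncountably many outer automorphisms. But $\Delta_v$ has height less than $h$. By Theorem~\ref{Thm:Rigid}, all these outer automorphisms come from the countable group $\operatorname{Aut}(\Delta_v)$. This is a contradiction.

\textbf{Step 4:} conclusion. For a non-cyclic vertex $v$ of $\wh T_\Delta$, there are vertices $v'\in\wh T_\Gamma$ and $v''\in\wh T_\Delta$ with $G_v\leq G_{v'}\leq G_{v''}$. Then $v''=v$, so $G_v=G_{v'}$. By symmetry, the two trees have the same non-cyclic vertex stabilisers. The cyclic vertex stabilisers are the non-trivial intersections of two distinct non-cyclic ones, and adjacency is inclusion of stabilisers. Thus the trees are equivariantly isomorphic.

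Finally, the classes $[\ell]$ for $\ell\in\wh{\partial v}$ depend only on $G_v$ and $\wh{\partial v}$. They are all equal at a surface vertex and distinct at a rigid vertex, so the types agree.
\end{proof}

\section{Recognition of Rigid Pairs}\label{Sec:Rigid}

We now prove Theorem~\ref{Thm:Rigid}. For one-ended groups we prove it for arbitrary patterns, finite or not, as this is needed in the induction.

\begin{proposition}\label{Prop:Free}
Suppose that Theorem~\ref{Thm:Rigid} holds, with arbitrary patterns, for one-ended groups of height at most $h$. Then it holds for freely decomposable groups of height at most $h$.
\end{proposition}
\begin{proof}
Let $(\Delta,P)$ and $(\Gamma,Q)$ be matched, with $P$ finite and $(\Delta,P)$ rigid. In Steps 1--3 we assume that $(\Gamma,Q)$ is rigid too. Choose trees $T_\Delta$ and $T_\Gamma$ by Lemma~\ref{Lem:Whitehead}. Let $\Fc$ be the forest of Proposition~\ref{Prop:Local}(b) for $(\Gamma,Q)$, and label the cells of $\wh T_\Gamma$ as in the proof of that proposition. By Corollary~\ref{Cor:Grushko}, the closure of every factor of $\Delta$ is a node of $\Fc$.

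\textbf{Step 1:} one component $\Fc_0$ contains the closures of all factors of $\Delta$ and of all hyperbolic lines of $P$.

The lines through an edge $e$ of $T_\Delta$ form a minimal relation. By Proposition~\ref{Prop:Local}(b), they lie in a single component $\Fc(e)$. Edges on a common axis give the same component. Hence so do all the edges at a vertex with trivial stabiliser.

It remains to consider an edge $e$ at a vertex $v$ with stabiliser $A\neq1$, and to show that $\ol A\in\Fc(e)$. Choose $1\neq b\in A$ preserving the component of $e$ in $\Wh(v)$. Then $b$ preserves $\Fc(e)$. Let $u$ be the vertex of $\wh T_\Gamma$ with stabiliser $\ol A$, and let $y$ be any vertex of $\wh T_\Gamma$ labelled $\Fc(e)$. Following a path in $\Fc(e)$, we can join $y$ to $by$ by a connected finite union $Y$ of edges and profinite axes, all labelled $\Fc(e)$. The chain
\[
(b-1)[u,y]=[y,by]
\]
is supported in $Y$. By Lemma~\ref{Lem:NoInv}, $[u,y]$ is supported in $\ol{\langle b\rangle}Y$. Taking boundaries gives $u\in\ol{\langle b\rangle}Y$, and since $b$ fixes $u$ we get $u\in Y$. The label of $u$ is the component of $\ol A$, so Step 1 follows.

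Thus $\Delta$ acts on the tree $\Fc_0$ with $P$ elliptic. The stabilisers of the edges at procyclic nodes are cyclic. By (P3), any other node meets $\Delta$ trivially unless it is the closure of a factor of $\Delta$.

\textbf{Step 2:} each factor $A$ of $\Delta$ fixes a sheet adjacent to $\ol A$.

The sheets $g\Gamma$ adjacent to $\ol A$ give a conjugacy class of models $A'=g\Gamma g^{-1}\cap\ol A$ of $\ol A$. The corresponding edges have stabilisers $A\cap A'$. Let $P_A$ be the pattern of all common lines of $A$ with respect to these models. It contains every line which meets some $A\cap A'$ non-trivially. By (P3), it also contains the lines of $P$ which lie in $A$.

We claim that $(A,P_A)$ is rigid. Suppose that a finite-index subgroup $A_0$ has a cyclic splitting $T'$ relative to $P_A$. Each group $A_0\cap A'$ consists of elliptic elements, so it fixes a vertex or an end of $T'$. In the second case it is locally cyclic, hence cyclic, and again fixes a vertex.

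Choose a finite-index subgroup $N\leq\Delta$ with $N\cap A=A_0$. In the $N$-tree $\Fc_0$, blow up the orbit of the node $\ol A$ using $T'$, and then collapse the old edges. The resulting action has cyclic edge stabilisers and no fixed point, and $P$ is elliptic. This contradicts the rigidity of $(\Delta,P)$ and proves the claim. By hypothesis, $A$ is therefore equal to one of the models $A'$.

\textbf{Step 3:} $\Delta$ is conjugate to $\Gamma$.

By Lemma~\ref{Lem:Forest}, the sheet found in Step 2 is unique, and all the other edges at $\ol A$ have cyclic stabilisers. For every factor $A$, collapse the edge from $\ol A$ to this sheet. We obtain a $\Delta$-tree with cyclic edge stabilisers in which $P$ is elliptic. By rigidity, $\Delta$ fixes a vertex of it. The collapsed subtrees are stars centred at sheets, so $\Delta$ fixes a vertex of $\Fc_0$. This vertex is not a node, since $\Delta$ is dense in $G$. Hence $\Delta\leq g\Gamma g^{-1}$ for some $g$, and equality follows.

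\textbf{Step 4:} $(\Gamma,Q)$ is always rigid.

Suppose not. After passing to an open subgroup of $G$, we may assume that $\Gamma$ has a one-edge splitting relative to $Q$ whose edge group is trivial or a line. The pair $(\Delta,P)$ is still rigid, and $\Delta$ is still freely decomposable.

If the edge group is trivial, then Proposition~\ref{Prop:OneEnded} for $(\Delta,P)$ and Lemma~\ref{Lem:Fix} show that $G$ fixes a vertex of the completed tree, which is false. If it is a line, then Lemma~\ref{Lem:Twist} gives uncountably many outer classes of automorphisms $\alpha$ of $G$ which preserve $\wh P$. But Steps 1--3 apply to the two rigid pairs $(\Delta,P)$ and $(\alpha\Delta,\alpha P)$. So each of these classes comes from $\operatorname{Aut}(\Delta)$, a contradiction.
\end{proof}

For one-ended groups we need a lemma on surfaces.

\begin{lemma}\label{Lem:Exponent}
Let $\Sigma,\Sigma'$ be models of a profinite group $K$. Suppose that they are fundamental groups of compact surfaces and that their boundary patterns are matched. Let $a,b\in\Sigma$ generate distinct boundary lines. If $a^\mu$ and $b^\nu$ generate boundary lines of $\Sigma'$, where $\mu,\nu\in\wh\Z^\times$, then $\mu,\nu\in\{\pm1\}$.
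\end{lemma}
\begin{proof}
The compact core of the cover corresponding to $H=\langle a,b\rangle$ is orientable, has Euler characteristic $-1$, and has at least two boundary components. It is therefore a pair of pants, whose third boundary component is $ab^{\pm1}$. The same applies to $H'=\langle a^\mu,b^\nu\rangle$, which has the same closure as $H$.

An open subgroup $H_0\leq\ol H$ determines a finite cover of each pair of pants. For sufficiently small open $N$ with $H_0\leq N\leq K$, these covers embed in the respective surfaces corresponding to $N$ \cite{Scott}. The mod $2$ intersection form on $H_1(N,k)$ is the same for both models. Indeed, it is pulled back from the dual of the cup product of the capped surface. That cup product can be read from the quotient of $N$ by its boundary subgroups, since surface groups are good.

The pullback of this form to $H_1(H_0,k)$ has rank twice the genus of either cover. So the two covers have the same genus. As they have the same degree, they also have the same number of boundary components. Hence $ab^{\pm1}$ and $a^\mu b^{\pm\nu}$ have equally many cycles in every finite transitive action of $\ol H$.

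Let $n\geq4$. Let $a$ act on $\Z/n$ by adding $1$, and let $b$ act as a product of two disjoint transpositions. Then $b^{\pm1}$ and $b^{\pm\nu}$ all act as $b$. The product $ab$ has one cycle if the two transposed pairs are linked in the cyclic order defined by $a$, and three cycles otherwise. So the cyclic orders defined by $a$ and $a^\mu$ have the same linked pairs. Two points are adjacent exactly when they are linked with no other pair, so $\mu\equiv\pm1\pmod n$. This holds for all $n\geq4$, and hence $\mu=\pm1$. The argument for $\nu$ is the same.
\end{proof}

\begin{proposition}\label{Prop:OE}
Let $h\geq2$, and suppose that Theorem~\ref{Thm:Rigid} holds for groups of height less than $h$. Then it holds, with arbitrary patterns, for one-ended groups of height at most $h$.
\end{proposition}
\begin{proof}
Let $(\Delta,P)$ and $(\Gamma,Q)$ be matched, with $(\Delta,P)$ rigid. We are free to pass to an open normal subgroup $N$ of $G$. Indeed, if $\Delta\cap N=\Gamma\cap N$, then every $\delta\in\Delta$ normalises this non-cyclic subgroup, so $\delta\in\Gamma$ by Lemma~\ref{Lem:Forest}.

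\textbf{Step 1:} there are splittings $T_\Delta$ and $T_\Gamma$ satisfying (J1) and (J2) which have the same completion $\wh T$, with the same types of vertices.

If the groups are not closed surface groups, this is Proposition~\ref{Prop:JSJ}. Otherwise both are. Choose $\ell\in P$, and conjugate $\Gamma$ so that it contains a line $\ell'$ with $\ol{\ell'}=\ol\ell$. By \cite{Scott}, after passing to an open normal subgroup, both surfaces are orientable and both lines are represented by simple closed curves. Let $T_\Delta$ and $T_\Gamma$ be the subdivided trees dual to these curves.

The doubles $\Delta*_\ell\Delta$ and $\Gamma*_{\ell'}\Gamma$ are models of $G\amalg_{\ol\ell}G$ of height two. Their non-cyclic JSJ vertex groups are the groups of the pieces obtained by cutting along the curves. Apply Proposition~\ref{Prop:JSJ} to the doubles, and then the folding map onto $G$. This shows that $\wh T_\Delta$ and $\wh T_\Gamma$ have the same non-cyclic vertex stabilisers. As in Step 4 of that proposition, the two completed trees coincide.

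In both cases we add the cyclic vertex groups to $P$ and to $Q$. The pairs remain matched, and $(\Delta,P)$ remains rigid. Let $\Fc$ be the forest associated with $\Gamma$ and the set of all its lines.

\textbf{Step 2:} let $\ell\in P$ be hyperbolic, and let $e_1,e_2$ be the edges of its axis at a non-cyclic vertex $v$. Then there is $g\in G$ such that $e_1,e_2\in gT_\Gamma$ and the sheet $g\Gamma$ is adjacent to $\ol\ell$.

The group $\ol\ell$ is the closure of a line of some $g\Gamma g^{-1}$. By Section~\ref{Sec:Trees}, that line is hyperbolic in $gT_\Gamma$ and has the same profinite axis as $\ell$. After multiplying $g$ on the left by an element of $\ol\ell$, we may assume that its axis in $gT_\Gamma$ passes through $v$. A profinite axis has just two edges at each vertex, so Step 2 follows.

\textbf{Step 3:} every non-cyclic vertex group $\Delta_v$ lies in a conjugate of $\Gamma$.

The groups $g\Gamma g^{-1}\cap G_v$ with $v\in gT_\Gamma$ form a conjugacy class of models of $G_v$. Their edge patterns are matched with $\partial v$. If $v$ is rigid, then $\Delta_v$ is one of these models, by (J5) and the hypothesis.

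Let $v$ be a surface vertex, put $\Sigma=\Delta_v$, and let $P_v$ be the pattern of all common lines of $\Sigma$. It contains $\partial v$. It contains every other line of $P$ which lies in $\Sigma$, because the closure of such a line fixes only the vertex $v$. Next, let $e_1,e_2$ and $g$ be as in Step 2, and let $c_i$ generate $\Delta_{e_i}$. By Lemma~\ref{Lem:Exponent}, both $c_1$ and $c_2$ lie in $g\Gamma g^{-1}$. So $P_v$ also contains the line through $c_1c_2$.

We claim that every non-peripheral closed geodesic on the surface crosses a geodesic of $P_v$. Suppose that some geodesic does not. It lifts to a two-sided simple closed curve in a finite cover, which corresponds to $N\cap\Sigma$ for some finite-index subgroup $N\leq\Delta$. Blow up the $N$-orbit of $v$ in $T_\Delta$ using the tree dual to this curve.

The elliptic lines of $P$ remain elliptic. For each passage of an axis through $v$, the elements $c_1,c_2,c_1c_2$ have geodesics which cross no lift of the curve. No lift therefore separates the boundary geodesics of $c_1$ and $c_2$ in the universal cover, since such a lift would cross the geodesic of $c_1c_2$. So $e_1$ and $e_2$ are attached to the same vertex of the dual tree, and the axes of $P$ avoid the new edges. Collapsing the old edges gives a cyclic splitting of $N$ relative to $P$. This contradiction proves the claim.

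The subsurfaces filled by finite subsets of $P_v$ increase and eventually stabilise. Hence some finite pattern, with $\partial v\subseteq P_v'\subseteq P_v$, already fills the surface. Cyclic splittings of a surface group relative to its boundary are dual to simple closed curves \cite[Section 5.1]{GL}, so $(\Sigma,P_v')$ is rigid. As $\Sigma$ is free, the hypothesis applies, and $\Sigma$ is one of the models $g\Gamma g^{-1}\cap G_v$.

\textbf{Step 4:} conclusion. By Step 3, the closures of the lines which meet a given non-cyclic vertex group non-trivially are adjacent to a common sheet. Since $T_\Delta$ is connected, the closures of all elliptic lines of $P$ lie in one component of $\Fc$. By Step 2, so do the closures of the hyperbolic ones. Thus $\Delta$ acts on this component, with cyclic edge stabilisers and with $P$ elliptic. By rigidity it fixes a vertex, which must be a sheet. Hence $\Delta$ is conjugate to $\Gamma$.
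\end{proof}

\begin{proof}[Proof of Theorems~\ref{Thm:JSJ} and~\ref{Thm:Rigid}]
Groups of height at most one are free, so for $h=1$ the hypothesis of Proposition~\ref{Prop:Free} is vacuous. Propositions~\ref{Prop:OE} and~\ref{Prop:Free}, applied alternately, then prove Theorem~\ref{Thm:Rigid} at every height. Theorem~\ref{Thm:JSJ} follows from Proposition~\ref{Prop:JSJ}.
\end{proof}

\section{Recognition of the Isomorphism Type}\label{Sec:Main}

It remains to assemble an isomorphism from the pieces.

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Regard $\Delta$ and $\Gamma$ as models of $G$. By Corollary~\ref{Cor:Grushko} and (P3), their conjugacy classes of factors correspond bijectively, and corresponding factors have isomorphic completions. Killing the factors in $G$ shows that the free parts have the same rank. So we may assume that both groups are one-ended.

Closed surface groups are distinguished by their abelianisations. In the remaining case, Theorem~\ref{Thm:JSJ} identifies the underlying graphs of the two JSJ decompositions. It also gives isomorphisms $\phi_x\colon\wh{\Delta_x}\to\wh{\Gamma_x}$ of the completed vertex and edge groups, which commute with the edge maps up to conjugation. It suffices to find isomorphisms $\theta_x\colon\Delta_x\to\Gamma_x$ with the same property.

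For each cyclic vertex $z$, choose generators of $\Delta_z$ and $\Gamma_z$. In these coordinates $\phi_z$ is multiplication by some $\mu_z\in\wh\Z^\times$. An edge $e$ at $z$ has the same index on both sides. Its groups inherit generators $c_e$ and $c_e'$, and we put $\mu_e=\mu_z$. At the non-cyclic endpoint $v$ of $e$, the element $\phi_v(c_e)$ is conjugate to $(c_e')^{\mu_e}$.

Suppose that $v$ is rigid. By Theorem~\ref{Thm:Rigid}, after a conjugation, $\phi_v$ restricts to an isomorphism $\theta_v\colon\Delta_v\to\Gamma_v$. By (P3), $\mu_e=\pm1$ for every edge $e$ at $v$, and $\theta_v(c_e)$ is conjugate in $\Gamma_v$ to $(c_e')^{\mu_e}$.

Suppose that $v$ is a surface vertex. The two surfaces have the same Euler characteristic and the same number of boundary components. Orientability is detected by torsion in the abelianisation modulo the boundary. So the surfaces are homeomorphic.

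If they are orientable, choose orientations, and let $\epsilon_e,\epsilon_e'=\pm1$ compare $c_e,c_e'$ with the boundary orientations. In homology with coefficients in $\wh\Z$, the relations among the boundary classes are generated by $\sum\epsilon_ec_e=0$ and $\sum\epsilon_e'c_e'=0$ respectively. Hence $\epsilon_e\epsilon_e'\mu_e$ is independent of the edge $e$ at $v$. If they are non-orientable, then $\phi_v$ matches their orientation covers, as these are the only orientable double covers. Applying the same argument there shows that the $\mu_e$ at $v$ agree up to sign.

Since the graph is connected, all the $\mu_z$ agree up to sign. After inverting some generators they all equal a single $\mu$, and we may take $\mu=1$ if there is a rigid vertex. On cyclic vertices and on edges, let $\theta_x$ match the chosen generators. On rigid vertices, keep the maps $\theta_v$ found above.

At an orientable surface vertex, $\epsilon_e\epsilon_e'$ is now independent of $e$. So there is a homeomorphism taking each oriented boundary curve $c_e$ to $c_e'$. At a non-orientable surface vertex, such a homeomorphism exists for any choice of boundary orientations. Let $\theta_v$ be induced by this homeomorphism. The maps $\theta_x$ form an isomorphism of graphs of groups, and hence $\Delta\cong\Gamma$.
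\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Limit}]
Let $\Delta$ be finitely generated and residually free, with $\wh\Delta\cong\wh\Gamma$. Either $\Delta$ is a hyperbolic limit group or it contains $\Z^2$ \cite[Lemma 4.15]{BCR}. Since $\Delta$ is residually torsion-free nilpotent, a copy of $\Z^2$ would embed in a finitely generated nilpotent quotient. Its closure in $\wh\Delta$ would then be $\wh\Z^2$. But the completion of a hyperbolic virtually special group contains no $\wh\Z^2$ \cite[Theorem D]{WZ17}. So $\Delta\in\Cc$, and Theorem~\ref{Thm:Main} applies.
\end{proof}

\begin{thebibliography}{GMRS98}

\bibitem[AF25]{AF} D. Ascari and J. Fruchter, \emph{Virtual homological torsion in graphs of free groups with cyclic edge groups}, arXiv:2505.20960.

\bibitem[BW13]{BW} H. Bigdely and D. T. Wise, \emph{Quasiconvexity and relatively hyperbolic groups that split}, Michigan Math. J. 62 (2013).

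\bibitem[Bow98]{Bow98} B. H. Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. 180 (1998).

\bibitem[Bow12]{Bow12} B. H. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012).

\bibitem[BCR16]{BCR} M. R. Bridson, M. D. E. Conder and A. W. Reid, \emph{Determining Fuchsian groups by their finite quotients}, Israel J. Math. 214 (2016).

\bibitem[CM22]{CaMa} M. Carrasco and J. M. Mackay, \emph{Conformal dimension of hyperbolic groups that split over elementary subgroups}, Invent. Math. 227 (2022).

\bibitem[CM11]{CM} C. H. Cashen and N. Macura, \emph{Line patterns in free groups}, Geom. Topol. 15 (2011).

\bibitem[Dun85]{Dun} M. J. Dunwoody, \emph{The accessibility of finitely presented groups}, Invent. Math. 81 (1985).

\bibitem[FM22]{FM} J. Fruchter and I. Morales, \emph{Virtual homology of limit groups and profinite rigidity of direct products}, arXiv:2209.14925.

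\bibitem[GJ23]{GJ} A. Garrido and A. Jaikin-Zapirain, \emph{Free factors and profinite completions}, Int. Math. Res. Not. (2023); arXiv:2207.00912.

\bibitem[GMRS98]{GMRS} R. Gitik, M. Mitra, E. Rips and M. Sageev, \emph{Widths of subgroups}, Trans. Amer. Math. Soc. 350 (1998).

\bibitem[GJZ08]{GJZ} F. Grunewald, A. Jaikin-Zapirain and P. A. Zalesskii, \emph{Cohomological goodness and the profinite completion of Bianchi groups}, Duke Math. J. 144 (2008).

\bibitem[GL17]{GL} V. Guirardel and G. Levitt, \emph{JSJ decompositions of groups}, Ast\'erisque 395 (2017).

\bibitem[HW08]{HW} F. Haglund and D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem[Hou26]{Hou} Y. Hou, \emph{Cubical residual complexes and profinite rigidity of real hyperbolic lattices}, arXiv:2609.16020.

\bibitem[JSZ26]{JSZ} A. Jaikin-Zapirain, H. Souza and P. Zalesskii, \emph{Profinite detection of free products and free factors}, arXiv:2603.16674.

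\bibitem[Min06]{Min06} A. Minasyan, \emph{Separable subsets of GFERF negatively curved groups}, J. Algebra 304 (2006).

\bibitem[Min23]{Min23} A. Minasyan, \emph{On double coset separability and the Wilson--Zalesskii property}, Bull. Lond. Math. Soc. 55 (2023).

\bibitem[Osi06]{Osin} D. V. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).

\bibitem[PP15]{PP} D. Puder and O. Parzanchevski, \emph{Measure preserving words are primitive}, J. Amer. Math. Soc. 28 (2015).

\bibitem[Rib17]{Ribes} L. Ribes, \emph{Profinite graphs and groups}, Springer, 2017.

\bibitem[Sco78]{Scott} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978).

\bibitem[Sel01]{Sela} Z. Sela, \emph{Diophantine geometry over groups I: Makanin--Razborov diagrams}, Publ. Math. IH\'ES 93 (2001).

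\bibitem[WX26]{WX} Z. Wang and X. Xu, \emph{Profinite rigidity of simple closed curves in surface groups}, arXiv:2607.16147.

\bibitem[Wil18]{Wil18} H. Wilton, \emph{Essential surfaces in graph pairs}, J. Amer. Math. Soc. 31 (2018).

\bibitem[Wil21]{Wil21} H. Wilton, \emph{On the profinite rigidity of surface groups and surface words}, C. R. Math. Acad. Sci. Paris 359 (2021).

\bibitem[WZ17]{WZ17} H. Wilton and P. Zalesskii, \emph{Distinguishing geometries using finite quotients}, Geom. Topol. 21 (2017).

\bibitem[WZ19]{WZ19} H. Wilton and P. Zalesskii, \emph{Profinite detection of $3$-manifold decompositions}, Compos. Math. 155 (2019).

\bibitem[Wis21]{Wise} D. T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton, 2021.

\bibitem[Wyk23]{Wyk} J. Wykowski, \emph{Profinite subgroup accessibility and recognition of amalgamated factors}, arXiv:2308.12185.

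\bibitem[Xu26]{Xu} X. Xu, \emph{Profinite rigidity in lattices of $\mathrm{PSL}(2,\mathbb C)$}, arXiv:2608.07350.

\end{thebibliography}
\end{document}
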